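\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\gr}{gr}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\bR}{\mathbf R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
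\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathscr K}

\title{Differential operators, cusps, and smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the reduced affine algebras $R$ in characteristic $0$ whose differential operators behave as they do on a smooth variety. Each of the following holds exactly when $R$ is Cohen--Macaulay and its normalization is smooth and bijective: $D(R)$ is Morita equivalent, or derived equivalent, to the ring of differential operators on a smooth variety; Kashiwara's equivalence holds for $D(R)$-modules; the higher derived functors of differential operators vanish; $JD(R)=D(R,J)$ for every ideal $J$. This is the converse to theorems of Ben-Zvi and Nevins. In particular, the algebra $D(R)$ decides whether a normal variety is smooth.

The proof goes through characteristic $p$. We show that each condition forces every indecomposable summand of the Frobenius pushforward to occur with multiplicity divisible by $p^{\dim R}$, and we prove a version of Kunz's theorem under this hypothesis.
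\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A basic question about the ring of differential operators $D(R)$ is whether it detects the singularities of $R$. The traditional proposal is Nakai's conjecture, that $R$ is smooth when $D(R)$ is generated by functions and derivations. That conjecture implies the Zariski--Lipman conjecture \cite{Rego}, to which a counterexample has recently been announced \cite{OAI}. The familiar ring-theoretic properties do not detect smoothness either: for a quotient singularity, $D(R)$ is simple and Noetherian of finite global dimension. In this article we identify exactly which singularities are invisible to the module theory of $D(R)$.

Call $R$ \emph{cuspidal} if it is Cohen--Macaulay and its normalization $\overline R$ is smooth and bijective over $R$. Smith and Stafford \cite{SS} proved that for a curve, $D(R)$ is Morita equivalent to $D(\overline R)$ if and only if $R$ is cuspidal. After work of Hart and Smith \cite{HS} and of Chamarie and Stafford \cite{CS}, Ben-Zvi and Nevins \cite{BZN} showed in every dimension that cuspidal rings have this Morita equivalence and satisfy Kashiwara's theorem. Their arguments run through a class of \emph{good} Cohen--Macaulay varieties, defined by a vanishing condition on local cohomology along the diagonal. The same condition is the vanishing of the derived functors of differential operators, introduced by Smith and Van den Bergh \cite{SVdB} and studied in \cite{Jef,Yang,JMMPQ}.

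In the converse direction, simplicity of $D(R)$ forces $R$ to be Cohen--Macaulay and unibranch \cite{VdB,CS}, and nonzero derived functors have been computed for particular singularities, including isolated quotient singularities \cite{SVdB,Jef,Yang}. To our knowledge, no earlier result rules out a normal singular variety with all of the properties above. We prove that there is none, and that each of these properties characterizes cuspidal rings (see Theorem~\ref{thm:main}).

The theorem also explains two phenomena studied by Berkesch, Chan, Klein, Matusevich, Page and Vassilev \cite{BCKMPV}. For a normal affine semigroup ring $R$, they found that operators on a quotient $R/J$ need not be induced from $R$, and that $JD(R)$ can be smaller than the module $D(R,J)$ of operators with image in $J$. They proved that equality for the canonical ideal characterizes the Gorenstein property. We show that, for an arbitrary normal ring, equality for all ideals characterizes smoothness.

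The proof reduces modulo a large prime $p$, where operators of bounded order become linear over $R^p$. As in \cite{SVdB}, the simple modules over $\End_{R^p}(R)$ correspond to the indecomposable $R^p$-summands of $R$, and their dimensions are the multiplicities of these summands. The main new step is to show that, if differential operators lift along surjections, then the derived pullback of such a module to a resolution of singularities carries integrable connections. Its class in $K$-theory is then a Frobenius pullback, which forces its dimension to be divisible by $p^{\dim R}$. This leaves room for only one summand, of rank one. Reduction modulo $p$ was used earlier by Tikaradze \cite{Tik} to study Morita equivalences in the case where both varieties are smooth.

\subsection*{Outline}
Section~\ref{sec:lifting} states the main theorem and introduces the lifting property. Section~\ref{sec:homological} relates this property to the homological and ideal-theoretic conditions. In Section~\ref{sec:frobenius}, we recognize cuspidal rings by a divisibility condition in characteristic $p$ and treat derived equivalences. In Section~\ref{sec:resolution}, we deduce the divisibility condition from the lifting property, which completes the proof. Section~\ref{sec:apps} contains applications.

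Throughout, $k$ is an algebraically closed field of characteristic $0$, and unadorned tensor products are over $k$. The $k$-algebra $R$ is reduced and finitely generated, and $X=\Spec R$ is connected of dimension $d\geq1$.

\section{Cuspidal rings and the lifting property}
\label{sec:lifting}

In this section we fix notation, state the main theorem, and record two elementary lemmas.

Let $\Delta\subset R\otimes R$ be the ideal of the diagonal. For $R$-modules $M$ and $N$, the module $D(N,M)$ of differential operators consists of the elements of $\Hom_k(N,M)$ that are killed by a power of $\Delta$. We write $D(R)=D(R,R)$. Since
\[
D(R,M)=\varinjlim_n\Hom_R\big((R\otimes R)/\Delta^{n+1},M\big),
\]
the functor $D(R,-)$ is left exact and commutes with direct limits and localization. Its right derived functors are denoted $\bR^iD(R,-)$. There is a natural map
\[
\mu_M\colon M\otimes_RD(R)\to D(R,M),\qquad \mu_M(m\otimes\delta)(f)=\delta(f)m,
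\]
which is bijective when $R$ is smooth.

Write $R=S/I$ with $S=k[x_1,\dots,x_n]$, and let $W=D(S)$ be the Weyl algebra. Let $\cK$ be the category of right $W$-modules in which every element is killed by a power of $I$. As $D(R)=\End_W(W/IW)$, the functor $\Hom_S(R,-)=\Hom_W(W/IW,-)$ takes $\cK$ to right $D(R)$-modules. Finally, for a ring $D$, let $\Perf(D)$ be the homotopy category of bounded complexes of finitely generated projective right $D$-modules.

\begin{defn}
The ring $R$ is \emph{cuspidal} if it is Cohen--Macaulay, its normalization $\overline R$ is smooth, and $\Spec\overline R\to X$ is bijective. A $k$-algebra $R'$ has the \emph{lifting property} if $D(R',-)$ is exact.
\end{defn}

\begin{thm}
\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item\label{c:cusp} $R$ is cuspidal.
\item\label{c:ideal} $JD(R)=D(R,J)$ for every ideal $J$ of $R$.
\item\label{c:lift} For every ideal $J$, every differential operator $R\to R/J$ lifts to an element of $D(R)$.
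\item\label{c:der} $\bR^iD(R,R)=0$ for all $i>0$.
\item\label{c:kash} $\Hom_S(R,-)$ is an equivalence from $\cK$ to the category of right $D(R)$-modules.
\item\label{c:diag} $R$ is Cohen--Macaulay, and $H^i_\Delta(M)=0$ for all $i>d$ and all $R\otimes R$-modules $M$.
\item\label{c:morita} $D(R)$ is $k$-linearly Morita equivalent to $D(T)$ for some smooth affine $k$-domain $T$.
\item\label{c:perf} There is a $k$-linear triangulated equivalence $\Perf(D(T))\simeq\Perf(D(R))$ for some smooth affine $k$-domain $T$.
\end{enumerate}
If $R$ is normal, then each of these conditions holds if and only if $R$ is smooth.
\end{thm}

That \eqref{c:cusp} implies the other conditions is due to Ben-Zvi and Nevins \cite{BZN}; our contribution is the converse implications. Three examples illustrate the statement.

\begin{example}
The ring $R=k[t^2,t^3]$ is cuspidal. After reduction modulo a prime $p$, it is free of rank $p$ over $\overline R{}^p$, so as an $R^p$-module it is a sum of $p$ copies of one module.
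\end{example}

\begin{example}
Let $R=k[x,y]/\langle xy\rangle$ and $\m=\langle x,y\rangle$. Differential operators preserve minimal primes, so they preserve $\m$, and elements of $\m D(R)$ send $\m$ into $\m^2$. Hence $x\partial_x$ lies in $D(R,\m)$ but not in $\m D(R)$.
\end{example}

\begin{example}
Let $R=k[x^2,xy,y^2]$, with homogeneous maximal ideal $\m$. Here $D(R)$ is the even part of the second Weyl algebra \cite{Kantor}. Condition \eqref{c:ideal} holds for the canonical ideal \cite[Theorem~5.1]{BCKMPV}, but it fails for $\m$: the operators of degree $0$ in $\m D(R)$ kill $x$, and $x\partial_x+y\partial_y$ does not. Modulo an odd prime $p$, the $R^p$-module $R$ has two indecomposable summands, with multiplicities $(p^2\pm1)/2$.
\end{example}

Condition \eqref{c:lift} says that each $\mu_{R/J}$ is surjective, and \eqref{c:ideal} says that each $\mu_{R/J}$ is injective.

\begin{lem}
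\label{lem:mu}
If $\mu_{R/J}$ is surjective (respectively, injective) for every ideal $J$, then so is $\mu_M$ for every module $M$. The ring $R$ has the lifting property if and only if every $\mu_M$ is surjective, and in that case every $\mu_M$ is bijective.
\end{lem}

\begin{proof}
The source of $\mu$ is a right exact functor and the target is left exact. By the snake lemma, surjectivity and injectivity of $\mu_M$ are each preserved under extensions. They are also preserved under direct limits, which gives the first claim. If every $\mu_M$ is surjective, then $D(R,-)$ preserves surjections. If $D(R,-)$ is exact, then a free presentation of $M$ shows that $\mu_M$ is bijective.
\end{proof}

Thus \eqref{c:lift} is the lifting property, and it implies \eqref{c:ideal}. The proof of Lemma~\ref{lem:mu} applies to any finitely generated $k$-algebra.

We say that a smooth affine algebra $B$ has \emph{coordinates} $t_1,\dots,t_e$ if the $dt_j$ form a basis of $\Omega_B$. The dual derivations are denoted $\partial_j$.

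\begin{lem}
\label{lem:product}
If $R$ has the lifting property and $B$ is smooth with coordinates, then $R\otimes B$ has the lifting property.
\end{lem}

\begin{proof}
Let $\delta\colon R\otimes B\to M$ have order $m$. For fixed $f\in R$, the map $b\mapsto\delta(f\otimes b)$ is an operator of order at most $m$ on $B$, so
\[
\delta(f\otimes b)=\sum_{|a|\leq m}\partial^a(b)\,\delta_a(f).
\]
Here $a!\,\delta_a$ is the restriction to $R$ of an iterated commutator of $\delta$ with the $t_j$, so $\delta_a\in D(R,M)$. Writing $\delta_a=\sum_j\varepsilon_{aj}(-)\,m_{aj}$ with $\varepsilon_{aj}\in D(R)$ shows that $\delta$ is the image of $\sum m_{aj}\otimes(\varepsilon_{aj}\otimes\partial^a)$ under $\mu_M$.
\end{proof}

\section{Homological and ideal-theoretic forms of the lifting property}
\label{sec:homological}

In this section we prove the implications of Theorem~\ref{thm:main} that do not need characteristic $p$. The material through Proposition~\ref{prop:formal} is essentially contained in \cite{SVdB,BZN,Jef,Yang}, and we include short proofs.

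For an $R$-module $M$, let $M_W=M\otimes_SW=D(S,M)$. This is an object of $\cK$, and we regard it as an $S$-module through the right action of $W$. For finitely generated $N$, we have
\[
\Hom_W(N_W,M_W)=\Hom_S(N,M_W)=D(N,M).
\]

\begin{lem}
\label{lem:ext}
For every $R$-module $M$, we have $\bR^iD(R,M)\cong\Ext^i_S(R,M_W)$. If $N$ is a finitely generated $R$-module with $\Ext^j_S(N,S)=0$ for $j\neq n-d$, and $N^\vee=\Ext_S^{n-d}(N,S)$, then
\[
\Ext^i_S(N,M_W)\cong H^{d+i}_\Delta(M\otimes N^\vee).
\]
\end{lem}

\begin{proof}
Let $\Delta'\subset R\otimes S$ be generated by the $n$ elements $x_j\otimes1-1\otimes x_j$. Then $M_W$ is the $\Delta'$-torsion submodule of $\Hom_R(R\otimes S,M)$. If $M$ is injective over $R$, this module is injective over $R\otimes S$, and hence over $S$ by flatness. Since $M\mapsto M_W$ is exact, the first formula follows. For the second, combine $\bR\Gamma_{\Delta'}(M\otimes S)\simeq M_W[-n]$ with $\bR\!\Hom_S(N,-)\simeq N^\vee\otimes^{\mathbf L}_S(-)[d-n]$.
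\end{proof}

\begin{lem}
\label{lem:generator}
Let $N$ be a finitely generated $R$-module with support $X$, and suppose that $\Ext^i_S(N,R_W)=0$ for all $i>0$. Then $\Hom_S(N,-)$ is an equivalence from $\cK$ to the category of right $D(N,N)$-modules.
\end{lem}

\begin{proof}
We show by descending induction that $\Ext^i_S(N,-)$ vanishes on $\cK$ for $i>0$. This is clear for $i>n$. If it holds for $i+1$, then $\Ext^i_S(N,-)$ is right exact on $\cK$, and it commutes with direct sums. It vanishes on $R_W$, hence on $M_W$ for every $R$-module $M$, and hence on each $W/I^rW$. Every object of $\cK$ is a quotient of a direct sum of the latter modules.

Thus $N_W$ is a finitely generated projective object of $\cK$. It is a generator, because every nonzero object has an associated prime in the support of $N$.
\end{proof}

\begin{prop}
\label{prop:formal}
In Theorem~\ref{thm:main}, we have $\eqref{c:cusp}\Rightarrow\eqref{c:diag}\Rightarrow\eqref{c:der}\Rightarrow\eqref{c:kash}\Rightarrow\eqref{c:lift}$ and $\eqref{c:cusp}\Rightarrow\eqref{c:morita}\Rightarrow\eqref{c:perf}$.
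\end{prop}

\begin{proof}
Suppose that $R$ is cuspidal. Then $\Delta(\overline R\otimes\overline R)$ has the same radical as the diagonal ideal of $\overline R$, which is locally generated by $d$ elements. Cohomological dimension is unchanged by finite surjective morphisms, so \eqref{c:diag} holds; see \cite[Proposition~2.11]{BZN}.

Lemma~\ref{lem:ext} gives $\eqref{c:diag}\Rightarrow\eqref{c:der}$, and Lemma~\ref{lem:generator} gives $\eqref{c:der}\Rightarrow\eqref{c:kash}$. An equivalence is exact, so \eqref{c:kash} implies that $D(R,M)=\Hom_S(R,M_W)$ is exact in $M$.

If $R$ is cuspidal, both lemmas apply to $N=R$ and to $N=\overline R$. By the equality of radicals above, the operators on the $R$-module $\overline R$ form the ring $D(\overline R)$. So $\cK$ is equivalent to the module categories of both $D(R)$ and $D(\overline R)$, which gives \eqref{c:morita}. Clearly \eqref{c:morita} implies \eqref{c:perf}.
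\end{proof}

\begin{prop}
\label{prop:ideals}
If $JD(R)=D(R,J)$ for every ideal $J$, then $R$ has the lifting property.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:mu}, every $\mu_M$ is injective, and we must prove surjectivity.

\emph{Step 1: $\mu_M$ is surjective when $M$ is torsion-free.} Let $\delta\in D(R,M)$. Since $R$ is generically smooth, $c\delta=\mu_M(w)$ for some nonzerodivisor $c$ and some $w$. The image of $w$ in $(M/cM)\otimes_RD(R)$ is killed by $\mu_{M/cM}$, so it is zero. Hence $w=cw'$, and $\delta=\mu_M(w')$ because $c$ acts injectively on $M$.

\emph{Step 2: $\Spec\overline R\to X$ is bijective.} Suppose that distinct closed points $x',x''$ lie over $x\in X$. Choose $g\in\overline R$ with $g(x')=0$ and $g(x'')=1$, and a nonzerodivisor $c$ with $c\overline R\subset R$. Let $y$ be a point over $x''$ on a resolution of singularities, and let $\Spec B$ be an affine neighborhood of $y$. Then $B$ is a torsion-free $R$-module. If $c$ vanishes to order $a$ at $y$, there is $\delta\in D(B)$ of order $a$ with $\delta(c)(y)=1$. It follows that $\delta(cg^r)(y)=1$ for all $r\geq0$.

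By Step 1, $\delta|_R=\sum b_j\delta_j$ with $b_j\in B$ and $\delta_j\in D(R)$. Each $\delta_j\circ c$ extends to a differential operator on the total quotient ring that maps $\overline R$ into $R$. So it is a differential operator on $\overline R$, and $\delta_j(cg^r)\in g\overline R$ for large $r$. This element of $R$ vanishes at $x'$, hence at $x$, and hence at $y$. This is a contradiction.

\emph{Step 3: the general case.} By Step 2 and connectedness, $R$ is a domain, and the normalization of $X\times X$ is bijective. So every local ring of $R\otimes R$ is unibranch and excellent, and its completion is a domain.

We use the standard comparison of symbolic and ordinary powers (compare \cite[\S7]{Har}). Fix $m$, and let $\q$ be an associated prime of $\Delta^{m+1}$. The extensions of the symbolic powers $\Delta^{(r)}$ to the completion of $(R\otimes R)_\q$ intersect in zero, by Krull's theorem applied at a prime lying over $\Delta$. By Chevalley's lemma, $\Delta^{(r)}$ lies in the $\q$-primary component of $\Delta^{m+1}$ for large $r$. Thus $\Delta^{(r)}\subset\Delta^{m+1}$ for some $r$.

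Every operator $R\to M$ of order at most $m$ is therefore the composite of the operator $R\to(R\otimes R)/\Delta^{(r)}$, $f\mapsto1\otimes f$, with an $R$-linear map to $M$. The module $(R\otimes R)/\Delta^{(r)}$ is torsion-free over $R$, so Step 1 finishes the proof.
\end{proof}

\section{Characterizing cuspidal rings via Frobenius}
\label{sec:frobenius}

In this section we introduce a divisibility condition in characteristic $p$ and show that it forces $R$ to be cuspidal. We then verify it under Condition \eqref{c:perf}.

\subsection{Reduction modulo $p$}
Any finite collection of $k$-varieties, coherent sheaves, points and maps is defined over a finitely generated $\mathbb Z$-subalgebra $C\subset k$. We say that a statement holds \emph{in a general reduction} if, for a suitable $C$, it holds after base change along every homomorphism $C\to\kappa=\overline{\mathbb F}_p$. Base change is indicated by a subscript $\kappa$, which we omit from points and ideals. By enlarging $C$, we can make $p$ exceed any given bound and impose finitely many statements at once.

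By generic freeness, finitely many exact sequences remain exact in a general reduction. Reducedness, normality, smoothness, normal crossings, the Cohen--Macaulay property at a given point, and the number of components or points in a given fiber are the same over $k$ and in a general reduction \cite[\S9]{EGA}. In particular, $\overline R_\kappa$ is the normalization of $R_\kappa$. Set
\[
\Lambda=\End_{R_\kappa^p}(R_\kappa).
\]
A differential operator on $R$ is a linear map out of one of the finitely generated modules $(R\otimes R)/\Delta^{m+1}$, so it is defined over some $C$. In characteristic $p$, an operator of order less than $p$ commutes with $p$-th powers. Therefore:
\begin{equation}
\label{eq:specialize}
\parbox{0.82\textwidth}{In a general reduction, any finitely many elements of $D(R)$ specialize to elements of $\Lambda$, and any finitely many equations among them continue to hold.}
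\end{equation}
All $\Lambda$-modules are left modules. They are $R_\kappa$-modules through $R_\kappa\subset\Lambda$.

\begin{defn}
We say that $R$ satisfies the \emph{divisibility condition} if, for each closed point $x\in X$, the following holds in a general reduction: every finite-dimensional $\Lambda$-module supported at $x$ has $\kappa$-dimension divisible by $p^d$.
\end{defn}

\subsection{A version of Kunz's theorem}
Kunz \cite{Kunz} proved that a ring of characteristic $p$ is regular if and only if its Frobenius map is flat. The next result plays the same role for cuspidal rings. The socle argument at the end of its proof is that of Koh and Lee \cite{KL}.

\begin{thm}
\label{thm:kunz}
If $R$ satisfies the divisibility condition, then $R$ is cuspidal.
\end{thm}

\begin{proof}
Fix a closed point $x$ with maximal ideal $\m$. We first make some choices over $k$. Let $z=z_1,\dots,z_h\in\m$ be a maximal $R_\m$-regular sequence, and let $u\in R$ represent a nonzero socle element of $R_\m/\langle z\rangle$. Choose $N\geq1$ with $u\notin\langle z\rangle+\m^N$. Let $\mathfrak r$ be the radical of $\m\overline R$. By the Artin--Rees lemma, $\mathfrak r^a\cap R\subset\m^N$ for some $a$. Pass to a general reduction with $p\geq a$ in which all of these properties persist.

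Let $A$ be the completion of $R_\kappa$ at $x$. It is reduced, and its normalization $\overline A=\overline R_\kappa\otimes_{R_\kappa}A$ has Jacobson radical $\mathfrak r\overline A$. Put $\Gamma=\End_{A^p}(A)=A^p\otimes_{R^p_\kappa}\Lambda$. Write $A\cong\bigoplus_jM_j^{\oplus a_j}$, where the $M_j$ are pairwise nonisomorphic indecomposable $A^p$-modules. The quotient of $\Gamma$ by its radical is the product of the matrix algebras $\mathrm{Mat}_{a_j}(\kappa)$. So there is a $\Lambda$-module of dimension $a_j$ supported at $x$, and $p^d$ divides $a_j$. Hence
\[
A\cong M^{\oplus p^d}
\]
for some $A^p$-module $M$.

At a minimal prime $\q$, the rank of $A$ over $A^p$ is $p^{\dim A/\q}\leq p^d$. So the torsion-free module $M$ has rank one at every minimal prime. Consequently $Z=\End_{A^p}(M)$ is a commutative ring with $A^p\subset Z\subset\overline A{}^p$, and $\Gamma\cong\mathrm{Mat}_{p^d}(Z)$. Central elements of $\Gamma$ are $A$-linear, so $Z\subset A$. In particular $Z$ is local, with maximal ideal $\mathfrak n$, say.

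We claim that $A$ is free over $Z$. The column module $V=Z^{\oplus p^d}$ is a faithful $\Gamma$-module, and so a faithful $A$-module. We have $A\cong V\otimes_ZM$ as $\Gamma$-modules, and therefore
\[
A\cong V\otimes_A(A\otimes_ZM)
\]
as $A$-modules. Counting minimal generators shows that $V$ is cyclic. Thus $V\cong A$, and the claim follows.

Next we show that $Z$ is regular. An element of $\mathfrak n$ is the $p$-th power of an element of $\mathfrak r\overline A$, so
\[
\mathfrak n\subset\mathfrak r^p\overline A\cap A\subset\m^NA.
\]
Let $G$ be the minimal free resolution of $\kappa$ over $Z$. Then $G\otimes_ZA$ is a free resolution of $A/\mathfrak nA$ whose matrices have entries in $\m^NA$. Since $A/\langle z\rangle$ has projective dimension $h$, the complex $G\otimes_ZA/\langle z\rangle$ is exact in degree $h+1$. If $G_{h+1}$ had a basis vector $v$, then $uv$ would be a cycle that is not a boundary. So $G_{h+1}=0$, and $Z$ is regular.

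As $Z$ is normal, it equals $\overline A{}^p$. So $\overline A$ is a regular local ring. Also $A$ is Cohen--Macaulay, being finite and free over $Z$. Returning to $k$, we find that $R_\m$ is Cohen--Macaulay, that exactly one point of $\Spec\overline R$ lies over $x$, and that this point is smooth.
\end{proof}

\subsection{Derived equivalences}

\begin{prop}
\label{prop:perf}
Condition \eqref{c:perf} of Theorem~\ref{thm:main} implies the divisibility condition.
\end{prop}

\begin{proof}
Let $e=\dim T$. We first check that $e\geq d$. We have $D(R)\cong\End(Q)$ for some $Q\in\Perf(D(T))$. The endomorphisms of $Q$ that act as zero on its total homology $H$ form a nilpotent ideal. But $D(R)$ has no nonzero nilpotents, since it embeds in a product of rings of differential operators on fields. Thus $D(R)$ embeds in $\End_{D(T)}(H)$. As $H$ is finitely generated, this algebra is a subquotient of a matrix algebra over $D(T)$, and so has Gelfand--Kirillov dimension at most $2e$. On the other hand, $D(R)$ contains $d$ functions that are algebraically independent on a $d$-dimensional component of $X$, and $d$ derivations that are linearly independent at its generic point. So its Gelfand--Kirillov dimension is at least $2d$.

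Let $P\in\Perf(D(R))$ be the image of $D(T)$, so that $D(T)\cong\End(P)$. By a theorem of Quillen \cite[\S6, Theorem~7]{Quillen}, $K_0(T)\to K_0(D(T))$ is an isomorphism. Hence there are idempotent matrices $\varepsilon_j$ over $T$, of sizes $r_j$, such that
\begin{equation}
\label{eq:K0}
[D(R)]=\sum_j\pm[P_j]\quad\text{in }K_0(D(R)),
\end{equation}
where $P_j$ is the summand of $P^{\oplus r_j}$ cut out by $\varepsilon_j$.

Choose finitely many generators for the algebra $T$ and for its module of derivations. A $T$-module with an integrable connection is the same as a family of operators, indexed by these generators, that satisfies a finite list of relations. Represent the generators by chain maps of $P$ and the relations by homotopies. Likewise, represent the terms of $P$ and of the $P_j$ by idempotent matrices, the splittings of the $P_j$ by chain maps and homotopies, and \eqref{eq:K0} by a stable isomorphism. Altogether we have finitely many matrices over $D(R)$ and finitely many equations, so \eqref{eq:specialize} applies.

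Now let $L$ be a finite-dimensional $\Lambda$-module in a general reduction. The specialized matrices define a complex $P\otimes_\Lambda L$. Its homology groups $H_i$ are finite-dimensional $T_\kappa$-modules with integrable connections, and \eqref{eq:K0} gives
\[
\dim L=\sum_j\pm\sum_i(-1)^i\dim\varepsilon_jH_i^{\oplus r_j}.
\]
Let $H'$ be the localization of $H_i$ at a closed point of $\Spec T_\kappa$. Local coordinates and their dual derivations make $H'$ a module over the $e$-th Weyl algebra of $\kappa$. This is an Azumaya algebra of degree $p^e$ \cite[Theorem~2.2.3]{BMR}, so $p^e$ divides $\dim H'$. Since $\varepsilon_jH'^{\,\oplus r_j}$ is a direct sum of copies of $H'$, we conclude that $p^e$ divides $\dim L$.
\end{proof}

\section{Connections on a resolution of singularities}
\label{sec:resolution}

In this section we assume that $R$ has the lifting property. Our goal is the following.

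\begin{thm}
\label{thm:divisible}
If $R$ has the lifting property, then it satisfies the divisibility condition.
\end{thm}

We fix a closed point $x\in X$ with maximal ideal $\m$. Every use of a general reduction below involves only finitely many data over $k$, and these data never depend on the $\Lambda$-module under consideration.

\subsection{Differential operators acting on Tor}
Let $B$ be a smooth affine $k$-algebra with coordinates, where we allow $B=k$, and put $R'=R\otimes B$. All free resolutions are taken to have terms of finite rank.

\begin{lem}
\label{lem:tor}
Let $M$ and $N$ be finitely generated $R'$-modules with free resolutions $G$ and $G'$.
\begin{enumerate}
\item[(a)] Every $\varphi\in D(M,N)$ is covered by a chain map $G\to G'$ whose components are differential operators. Two such chain maps are homotopic through differential operators.
\item[(b)] Fix finitely many such operators $\varphi$, finitely many equations between sums of composites of them, and an integer $i_0$. In a general reduction, for every $\Lambda$-module $L$ and every $i\leq i_0$, the chain maps of \textup{(a)} induce $\kappa$-linear maps
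\[
\Tor_i^{R_\kappa}(M_\kappa,L)\to\Tor_i^{R_\kappa}(N_\kappa,L)
\]
that satisfy the given equations. They are the usual maps when $\varphi$ is $R'$-linear, and they commute with restriction to affine open subsets of $\Spec B$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:product}, each functor $D(G_i,-)$ is exact. So the usual proof of the comparison theorem for projective resolutions gives (a).

For (b), note that $L'=L\otimes_\kappa B_\kappa$ is a module over
\[
\Lambda\otimes_\kappa\End_{B_\kappa^p}(B_\kappa)=\End_{(R'_\kappa)^p}(R'_\kappa).
\]
In a general reduction, $G_\kappa\otimes_{R'_\kappa}L'$ computes $\Tor_i^{R'_\kappa}(M_\kappa,L')=\Tor_i^{R_\kappa}(M_\kappa,L)$ for $i\leq i_0$. In this range, the chain maps covering the given operators and the homotopies witnessing the given equations are finitely many matrices over $D(R')$. By \eqref{eq:specialize} applied to $R'$, they act on the terms of these complexes, which are direct sums of copies of $L'$. Resolutions, chain maps and their actions on $L'$ all restrict to affine open subsets of $\Spec B$.
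\end{proof}

Write $\cO$ for the local ring of $R_\kappa$ at $x$. If $L$ is an $\cO$-module of finite length and finite projective dimension, and $N$ is finitely generated, set $\chi(L,N)=\sum_i(-1)^i\dim_\kappa\Tor^{\cO}_i(L,N)$. This is additive in $N$.

\begin{lem}
\label{lem:pd}
In a general reduction, the following hold.
\begin{enumerate}
\item[(a)] For every finitely generated $\Lambda$-module $L$, the $\cO$-module $L_x$ has projective dimension at most $d$.
\item[(b)] The ring $\cO$ is a domain.
\item[(c)] If $L$ is a finite-dimensional $\Lambda$-module supported at $x$, then $\chi(L,N)=\rank(N)\dim L$ for every finitely generated $\cO$-module $N$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $G$ be a free resolution of $k=R/\m$, and let $K$ be the Koszul complex on $n$ generators of $\m$. For large $r$, the subcomplex $K'$ with terms $\m^{r-i}K_i$ is exact. Indeed, it is the part of degree $r$ of the Koszul complex on generators of the irrelevant ideal of the Rees algebra of $\m$.

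The $k$-linear map $k\to R/\m^r$ with $1\mapsto1$ is a differential operator. It gives a chain map $\overline\varphi\colon G\to K/K'$ concentrated in degree $0$. We lift $\overline\varphi$ to a chain map $\varphi\colon G\to K$ of differential operators, one degree at a time. Given $\varphi_{i-1}$, choose any lift $\varphi'_i$ of $\overline\varphi_i$. Then $\mathrm d\varphi'_i-\varphi_{i-1}\mathrm d$ takes values in the cycles of $K'_{i-1}$, so it lifts to an operator $G_i\to K'_i$. Subtract this operator from $\varphi'_i$ to obtain $\varphi_i$.

Compose $\varphi$ with a linear comparison map $K\to G$. The result covers the identity of $k$ and vanishes in degree $n+1$. By Lemma~\ref{lem:tor}, the identity map of $\Tor^{R_\kappa}_{n+1}(\kappa,L)$ is zero. So $L_x$ has finite projective dimension, which is at most $d$ by the Auslander--Buchsbaum formula.

(b) Let $\p\subset\m$ be a prime of $R_\kappa$. The Frobenius power $\p^{[p]}$ is a $\Lambda$-submodule of $R_\kappa$. By (a), $\cO/\p^{[p]}\cO$ has a finite free resolution, and so it has the same rank at all minimal primes of $\cO$. Taking $\p$ minimal shows that the reduced ring $\cO$ has only one minimal prime.

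(c) If $\p\cO\neq0$, the alternating sum of the ranks in this resolution is zero, so $\chi(L,\cO/\p^{[p]}\cO)=0$. A prime filtration of $\cO/\p^{[p]}\cO$ contains $\cO/\p\cO$ at least once, and its other factors correspond to larger primes. Descending induction on $\p$ gives $\chi(L,\cO/\p\cO)=0$. Since $\chi(L,\cO)=\dim L$, the formula follows from a prime filtration of $N$.
\end{proof}

By (b), only one component of $X$ passes through $x$. As $x$ was arbitrary and $X$ is connected, $X$ is irreducible.

\subsection{The connections}
By Hironaka's theorem, there is a projective birational morphism $\pi\colon Y\to X$, with $Y$ smooth, such that $E=\pi^{-1}(x)_{\mathrm{red}}$ is a simple normal crossing divisor. Cover $Y$ by finitely many affine charts $U=\Spec B$ with coordinates $t_1,\dots,t_d$, chosen so that each component of $E$ meeting $U$ is defined there by one of the coordinates.

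In a general reduction, let $L$ be a finite-dimensional $\Lambda$-module supported at $x$, and put $\cT_i=\mathbf L_i\pi^*L$. Thus $\cT_i(U_\kappa)=\Tor_i^{R_\kappa}(B_\kappa,L)$. These are coherent sheaves on $Y_\kappa$ supported on $E_\kappa$, and they vanish for $i>d$ by Lemma~\ref{lem:pd}.

\begin{prop}
\label{prop:connection}
In a general reduction, for every such $L$, each $\cT=\cT_i$ has an integrable connection $\nabla$ with the following property on every chart:
\begin{equation}
\label{eq:tangent}
\text{if $t_l$ defines a component of $E$ and $j\neq l$, then }\ \nabla(\partial_j)^p\,\cT\subset t_l\cT.
\end{equation}
\end{prop}

\begin{proof}
Regard $B$ as a cyclic $R\otimes B$-module through multiplication. Each $\partial_j$ is a differential operator on this module. We have $[\partial_j,\partial_l]=0$, and $[\partial_j,b]=\partial_j(b)$ for $b$ in a finite set of algebra generators of $B$. On the intersection of two charts, which is affine, the two systems of derivations are related by equations $\partial'_j=\sum_lg_{jl}\partial_l$. By Lemma~\ref{lem:tor}, the $\partial_j$ induce operators $\nabla(\partial_j)$ on $\cT_i(U_\kappa)$ that satisfy all these equations. They therefore define an integrable connection on $\cT_i$.

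Suppose that $t_l$ defines a component of $E$ and that $j\neq l$. Then $\partial_j$ induces an operator on $B/t_lB$ compatible with the projection from $B$. The long exact sequence of Tor gives an injection
\[
\cT_i(U_\kappa)/t_l\cT_i(U_\kappa)\hookrightarrow\Tor_i^{R_\kappa}(B_\kappa/t_lB_\kappa,L),
\]
and by Lemma~\ref{lem:tor} it commutes with the actions of $\partial_j$.

The module $B/t_lB$ is killed by $\m$. So if $G$ is an $R$-free resolution of $k$, the tensor product over $k$ of $G$ with the complex $B\xrightarrow{t_l}B$ is a free resolution of $B/t_lB$ over $R\otimes B$. The chain map $1\otimes\partial_j$ of this resolution covers $\partial_j$. Its $p$-th power acts as zero, because $\partial_j^p=0$ on $B_\kappa$. This proves \eqref{eq:tangent}.
\end{proof}

\subsection{Classes in the Grothendieck group}
From now on we work over $\kappa$ and drop the subscript from $Y$, $E$ and $B$. Let $F$ denote absolute Frobenius, and let $K_E(Y)$ be the Grothendieck group of coherent sheaves on $Y$ supported on $E$. Since $Y$ is smooth, $F^*$ is exact and acts on $K_E(Y)$.

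We use two standard facts. First, the $p$-curvature makes a sheaf with integrable connection a module over the functions on the Frobenius twist of $T^*Y$, acting by endomorphisms of the connection. On a chart, this is the action of $B^p[\nabla(\partial_1)^p,\dots,\nabla(\partial_d)^p]$; see \cite[\S1.3]{BMR}. Second, by Cartier's theorem \cite[Theorem~5.1]{Katz}, a coherent sheaf with an integrable connection of $p$-curvature zero is a Frobenius pullback.

\begin{lem}
\label{lem:class}
Let $\cT$ be a coherent sheaf supported on $E$, with an integrable connection satisfying \eqref{eq:tangent}. Then $[\cT]\in F^*K_E(Y)$.
\end{lem}

\begin{proof}
For a nonempty set $\sigma$ of components of $E$, let $E_\sigma$ be their intersection. Let $\cJ_\sigma$ be the ideal of the conormal bundle of $E_\sigma$ in the twisted cotangent bundle. On a chart meeting $E_\sigma$, identify $\sigma$ with a set of indices of coordinates. Then $\cJ_\sigma$ is generated by the $t_l^p$ for $l\in\sigma$ and the $\nabla(\partial_j)^p$ for $j\notin\sigma$.

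Let $y\in E$, and let $\sigma$ be the set of components through $y$. Choose $l\in\sigma$. For $j\notin\sigma$, the $\cO_Y$-linear operator $\nabla(\partial_j)^p$ is nilpotent on $\cT/t_l^p\cT$ by \eqref{eq:tangent}. So over $y$, the support of $\cT$ in the twisted cotangent bundle lies in the conormal bundle of $E_\sigma$. It follows that some product of the ideals $\cJ_\sigma$ kills $\cT$. This gives a finite filtration of $\cT$ by subconnections in which each quotient is killed by a single $\cJ_\sigma$. It therefore suffices to treat a connection $\cT$ with $\cJ_\sigma\cT=0$.

Let $\cI$ be the ideal of $E_\sigma$ in $Y$. Then $\cI^{[p]}\cT=0$, and there is a natural surjection
\begin{equation}
\label{eq:gr}
\gr_{\cI}(\cO_Y/\cI^{[p]})\otimes_{\cO_{E_\sigma}}\cT/\cI\cT\longrightarrow\gr_{\cI}\cT.
\end{equation}
It is also injective. Indeed, suppose that $\sum_at^av_a\in\cI^{m+1}\cT$, where $t^a$ runs over the monomials of degree $m$ in the $t_l$, $l\in\sigma$, with all exponents less than $p$. Applying $\nabla(\partial)^b$ for one such exponent $b$ gives $b!\,v_b\in\cI\cT$. By \eqref{eq:gr}, the class $[\cT]$ depends only on the sheaf $\cT/\cI\cT$.

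This sheaf has an integrable connection on $E_\sigma$ with $p$-curvature zero, so it is $F^*\mathcal G$ for a coherent sheaf $\mathcal G$ on $E_\sigma$. Let $\iota\colon E_\sigma\to Y$ be the inclusion. The sheaf $F^*\iota_*\mathcal G$, with its canonical connection, is also killed by $\cJ_\sigma$, and its restriction to $E_\sigma$ is also $F^*\mathcal G$. Hence $[\cT]=F^*[\iota_*\mathcal G]$.
\end{proof}

The last step uses the eigenvalues of Frobenius on Grothendieck groups, as in the theory of Dutta multiplicities \cite{Roberts}.

\begin{proof}[Proof of Theorem~\ref{thm:divisible}]
In a general reduction, let $L$ be a finite-dimensional $\Lambda$-module supported at $x$, and let $\gamma=\sum_i(-1)^i[\cT_i]\in K_E(Y)$. By Proposition~\ref{prop:connection} and Lemma~\ref{lem:class}, we have $\gamma=F^*\beta$ for some $\beta\in K_E(Y)$. Since $E$ is proper, the Euler characteristic defines a homomorphism $\chi\colon K_E(Y)\to\mathbb Z$.

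For $m\geq0$, the morphism $f=\pi\circ F^m$ is proper and generically finite of degree $p^{md}$. The class of $\mathbf Lf^*L$ is $(F^*)^m\gamma$. As $\kappa$ is perfect, the projection formula and Lemma~\ref{lem:pd}(c) give
\begin{equation}
\label{eq:chi}
\chi\big((F^*)^m\gamma\big)=\sum_j(-1)^j\chi\big(L,(R^jf_*\cO_Y)_x\big)=p^{md}\dim L.
\end{equation}

If $V\subset E$ is a closed subvariety of codimension $c$ in $Y$, then $F^*\cO_V$ has length $p^c$ at the generic point of $V$. So $F^*-p^c$ sends classes supported in codimension at least $c$ to classes supported in codimension at least $c+1$. Hence $\prod_{c=1}^d(F^*-p^c)=0$ on $K_E(Y)$. Choose $g\in\mathbb Q[s]$ with
\[
s\,g(s)\equiv1\pmod{\textstyle\prod_{c=1}^d(s-p^c)}.
\]
Then $\beta=g(F^*)\gamma$ in $K_E(Y)\otimes_{\mathbb Z}\mathbb Q$. By \eqref{eq:chi},
\[
\chi(\beta)=g(p^d)\dim L=p^{-d}\dim L.
\]
The left side is an integer, so $p^d$ divides $\dim L$.
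\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:formal} gives $\eqref{c:cusp}\Rightarrow\eqref{c:diag}\Rightarrow\eqref{c:der}\Rightarrow\eqref{c:kash}\Rightarrow\eqref{c:lift}$ and $\eqref{c:cusp}\Rightarrow\eqref{c:morita}\Rightarrow\eqref{c:perf}$. Conditions \eqref{c:ideal} and \eqref{c:lift} are equivalent by Lemma~\ref{lem:mu} and Proposition~\ref{prop:ideals}. Each of \eqref{c:lift} and \eqref{c:perf} implies the divisibility condition, by Theorem~\ref{thm:divisible} and Proposition~\ref{prop:perf} respectively. The divisibility condition implies \eqref{c:cusp} by Theorem~\ref{thm:kunz}. Finally, a normal ring is cuspidal exactly when it is smooth.
\end{proof}

\section{Applications}
\label{sec:apps}

In this section we draw some consequences of Theorem~\ref{thm:main}.

\subsection{The diagonal}
Ben-Zvi and Nevins call a Cohen--Macaulay variety \emph{good} if, locally, $H^{d+1}_\Delta(M\otimes\omega_R)=0$ for all $R$-modules $M$ \cite[Definition~2.9]{BZN}. By Lemma~\ref{lem:ext}, this is the lifting property.

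\begin{cor}
\label{cor:good}
A Cohen--Macaulay variety over $k$ is good if and only if its normalization is smooth and bijective. In particular, a normal Cohen--Macaulay variety is smooth if and only if its diagonal is locally a set-theoretic complete intersection.
\end{cor}

\begin{proof}
Both statements are local. The first is $\eqref{c:cusp}\Leftrightarrow\eqref{c:lift}$. If the diagonal is locally cut out set-theoretically by $d$ equations, then \eqref{c:diag} holds.
\end{proof}

\begin{example}
Corollary~\ref{cor:good} fails in characteristic $p$. The surface $z^p=xy$ is normal and singular, and its diagonal is cut out set-theoretically by $x-x'$ and $y-y'$. The proof above uses that the same finite set of operators works for all large primes.
\end{example}

\subsection{Weyl algebras}
One direction of the next statement is \cite[Corollary~1.3]{Yang}.

\begin{cor}
Let $f\in S$ be squarefree and nonconstant. Then $W=fW+Wf$ if and only if the normalization of $V(f)$ is smooth and bijective.
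\end{cor}

\begin{proof}
For $R=S/\langle f\rangle$, Lemma~\ref{lem:ext} gives $\bR^1D(R,R)=W/(fW+Wf)$ and $\bR^iD(R,R)=0$ for $i>1$. Apply Theorem~\ref{thm:main} to each connected component of $V(f)$.
\end{proof}

\begin{cor}
If there is a unital $k$-algebra homomorphism from the $d$-th Weyl algebra to $D(R)$, then $R$ is cuspidal. If moreover $R$ is normal, then it is smooth.
\end{cor}

\begin{proof}
By \eqref{eq:specialize}, in a general reduction every $\Lambda$-module is a module over the $d$-th Weyl algebra of $\kappa$. So the divisibility condition holds, and Theorem~\ref{thm:kunz} applies.
\end{proof}

\subsection{Quotient rings and toric face rings}
For an ideal $J$, let $\mathbb I(J)=\{\delta\in D(R)\mid\delta(J)\subset J\}$. When $R$ is smooth, the natural map
\begin{equation}
\label{eq:SS}
\mathbb I(J)/JD(R)\longrightarrow D(R/J)
\end{equation}
is an isomorphism \cite[Proposition~1.6]{SS}. Its analogue for normal affine semigroup rings is the subject of \cite[\S\S4--5]{BCKMPV}.

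\begin{cor}
The map \eqref{eq:SS} is an isomorphism for every ideal $J$ if and only if $R$ is cuspidal. A toric face ring has this property if and only if it is a Cohen--Macaulay affine semigroup ring $k[M]$ such that the saturation $\overline M$ of $M$ is a free commutative monoid, and each face of $M$ generates the same group as the corresponding face of $\overline M$.
\end{cor}

\begin{proof}
The kernel of \eqref{eq:SS} is $D(R,J)/JD(R)$, so injectivity for all $J$ is Condition \eqref{c:ideal}. Surjectivity follows from Condition \eqref{c:lift}.

A cuspidal toric face ring is a domain, so its fan has a single maximal cone, and the ring is an affine semigroup ring $k[M]$. Its normalization $k[\overline M]$ is smooth exactly when $\overline M$ is free. On the torus orbit corresponding to a face, the normalization map is an isogeny. Its degree is the index of the group generated by that face of $M$ in the group generated by the corresponding face of $\overline M$.
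\end{proof}

\end{document}
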